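# Arithmetic surfaces with systole (4/3) log g in every genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $g\ge2$ we construct a closed arithmetic hyperbolic surface of genus $g$ with systole at least $\frac43\log g-C$ and with at least $c_\varepsilon g^{4/3-\varepsilon}$ systoles. These bounds, due to Buser–Sarnak and Schmutz Schaller, were known along sparse sequences of genera. The best systolic constant known in every genus was $1$, even without arithmeticity. All our surfaces cover one surface of genus two, and their systoles can be prescribed up to an exponentially small error. The main tool is a way of gluing congruence covers of different levels without creating short geodesics.

## 1. Introduction

Surfaces are connected and orientable, and covers are unbranched. For a closed hyperbolic surface $X$, let $\operatorname{sys}X$ be the length of a shortest closed geodesic, and let $\operatorname{Kiss}X$ be the number of unoriented closed geodesics of that length. Let $s(g)$ be the largest systole in genus $g$. An area argument gives $s(g)\le2\log(4g-2)$.

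### Previous results

Following work of Brooks [Br], Buser and Sarnak [BS] used congruence covers to prove
$$s(g)\ge\tfrac43\log g-O(1)\qquad\text{along a sparse sequence of genera.}$$
Katz, Schaps and Vishne [KSV] extended this to congruence towers over all closed arithmetic surfaces. No larger constant is known along any sequence, and Schmutz Schaller [S2] conjectured that $s(g)\le\frac43\log g+O(1)$. He also constructed a sparse sequence of surfaces with $\operatorname{Kiss}\ge g^{4/3-\varepsilon}$ [S1].

The bounds valid in every large genus have been weaker:

| Source | Lower bound for $\liminf s(g)/\log g$ |
|---|---|
| Buser–Sarnak [BS] | a positive constant |
| Katz–Sabourau [KS] | $19/120$ |
| Liu–Petri [LP] | $2/9$ |
| Cai [C] | $1$, with $s(g)\ge\log g-12\log\log g$ |

Dória [D] asked how the systoles of *arithmetic* surfaces of a given genus are distributed. For every large $g$ and every large $a\le c\log g$, he found an arithmetic surface of genus $g$ with systole between $c'\sqrt a$ and $C'a$. This gives systole at least $c''\sqrt{\log g}$.

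### New results

**Theorem 1.** There is a constant $C$ such that for every $g\ge2$ there is a closed arithmetic hyperbolic surface $Z_g$ of genus $g$ with
$$\operatorname{sys}Z_g\ge\tfrac43\log g-C.$$
The same surfaces satisfy $\operatorname{Kiss}Z_g\ge c_\varepsilon g^{4/3-\varepsilon}$ for every $\varepsilon>0$, with $c_\varepsilon>0$ independent of $g$. In particular,
$$\liminf_{g\to\infty}\frac{s(g)}{\log g}\ge\frac43.$$

This follows from an exact statement. Put
$$L_N=2\operatorname{arccosh}(3N^2-1)=4\log N+2\log 6+O(N^{-2}).$$

**Theorem 2.** There are an arithmetic surface $S_0$ of genus two and constants $N_0,C_0$ with the following property. For all integers $N\ge N_0$ and $n\ge C_0N^3$, there is a cover $Z\to S_0$ of degree $n$, hence of genus $n+1$, with
$$\operatorname{sys}Z=L_N,\qquad \operatorname{Kiss}Z\ge c_\varepsilon\,nN^{1-\varepsilon}\quad\text{for every }\varepsilon>0.$$

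**Corollary.** There is a constant $C$ such that, for every $g$ and every $0\le L\le\frac43\log g-C$, some arithmetic surface $Z$ of genus $g$ satisfies $|\operatorname{sys}Z-L|\le Ce^{-L/4}$.

The method applies to every arithmetic surface, at the cost of a divisibility condition on the degree.

**Theorem 3.** For every closed arithmetic hyperbolic surface $S$ there are an integer $m_S\geq 1$ and a constant $C_S$ such that, for every positive multiple $n$ of $m_S$, some cover of $S$ of degree $n$ has systole at least $\frac43\log n-C_S$.

If Schmutz Schaller's conjecture holds, Theorem 1 determines $s(g)$ up to an additive constant in every genus. The preprint [BM] announces the conjectured upper bound. We do not use it, and we treat the conjecture as open, because Proposition 3.3 there, applied with $f(x)=0.9\log x$, would contradict the Buser–Sarnak examples.

### The method

A congruence cover of level about $P$ has degree about $P^3$ and systole at least $4\log P-O(1)$. We write the desired degree as a sum of such degrees and glue the corresponding covers.

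Combining congruence objects by additive prime number theory goes back to [BS], and [D] does this for graphs. Gluing along geodesics with wide collars is also a known technique; see [AM]. The difficulty is that the result covers the base surface only if the gluing curves lie over *the same* closed geodesic of the base, with the same degree.

The new ingredient is Proposition 7. Given boundedly many congruence groups of comparable level, it finds one element whose geodesic is simple and nonseparating in all the corresponding surfaces, with a collar of total width $\frac52\log P$ in each. Every geodesic created by the gluing then has length at least $5\log P$.

We use standard facts on quaternion algebras [V], and theorems of Hua, Erdős–Graham and Siegel. They are stated where needed.

## 2. Counting in congruence subgroups

Let $F\subset\mathbb R$ be a totally real number field with ring of integers $O_F$. Let $Q$ be a quaternion division algebra over $F$ that is split at the given real place and ramified at the other real places. Let $\mathcal O$ be a maximal order, and let $\mathcal O^1\subset\mathrm{SL}_2(\mathbb R)$ be its group of elements of reduced norm one.

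Fix a torsion-free subgroup $\Gamma\subset\mathcal O^1$ of finite index, and put $S=\Gamma\backslash\mathbb H$. Every closed arithmetic surface has a finite cover of this form. Implied constants may depend on these data, and on $\varepsilon$ when it appears.

Let $o=i\in\mathbb H$ and $D=\operatorname{diam}S$, so that every point of $\mathbb H$ is within $D$ of $\Gamma o$. Write
$$|\gamma|=d(o,\gamma o),\qquad B(R)=\{\gamma\in\Gamma:|\gamma|\le R\},$$
and let $\ell(\gamma)$ be the translation length of $\gamma$. The set $B(R)$ is closed under inversion. Comparing areas shows that $\#B(R)\asymp e^R$ for $R\ge0$, and that every ball of radius $R$ contains $O(e^R)$ points of $\Gamma o$.

For a nonzero ideal $I\subset O_F$, put $\Gamma[I]=\Gamma\cap(1+I\mathcal O)$.

**Definition.** A *block of level $N$* is a normal subgroup $\Delta$ of $\Gamma$ such that $[\Gamma:\Delta]\le N^3$ and $\Delta\subset\Gamma[I]$ for some ideal $I$ of norm $N$.

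The next lemma combines the trace estimate of [BS, KSV] with the counting argument of Sarnak–Xue [SX]. We prove the form we need.

**Lemma 4.** Let $\Delta$ be a block of level $N$. Then $\operatorname{sys}(\Delta\backslash\mathbb H)\ge4\log N-O(1)$. Moreover, for all $R\ge0$ and $\varepsilon>0$,
$$\#\big((\Delta\setminus\{1\})\cap B(R)\big)\ll e^{(1+\varepsilon)R}N^{-3}.$$

*Proof.* Let $\gamma=1+x\in\Gamma[I]$. The equation $\operatorname{nrd}\gamma=1$ gives
$$\operatorname{tr}\gamma-2=-\operatorname{nrd}x\in I^2.\tag{1}$$
This is nonzero if $\gamma\ne1$, because $Q$ is a division algebra. At the other real places, traces lie in $[-2,2]$. Taking norms, we see that distinct traces of elements of $\Gamma[I]$ differ by at least $4^{1-[F:\mathbb Q]}N^2$. In particular $|\operatorname{tr}\gamma-2|\gg N^2$ for $\gamma\ne1$, which gives the systole bound.

Choose a standard basis $1,\mathbf i,\mathbf j,\mathbf{ij}$ of $Q$ with $\mathbf i^2=\alpha$ and $\mathbf j^2=\beta$ in $O_F$. Choose an integer $h\ge1$ such that $h\mathcal O$ lies in the $O_F$-span of this basis. For $\gamma\in\Gamma[I]\cap B(R)$ write
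$$h\gamma=x_0+x_1\mathbf i+x_2\mathbf j+x_3\mathbf{ij}.$$
Then $x_1\in I$. Put $H=e^{R/2}$. Each $x_\nu$ is $O(H)$ at the given real place and $O(1)$ at the others.

We may assume that $H\gg N^2$, since otherwise there are no nontrivial elements to count. The spacing of traces leaves $O(H/N^2)$ choices for $x_0$. Distinct values of $x_1$ differ by $\gg N$, again by taking norms, so there are $O(H/N)$ choices for $x_1$.

Given $x_0$ and $x_1$, the equation
$$\beta(x_2^2-\alpha x_3^2)=x_0^2-\alpha x_1^2-h^2$$
prescribes the norm of the algebraic integer $z=x_2+x_3\sqrt\alpha$ in the fixed quadratic extension $F(\sqrt\alpha)$. If this norm is zero, then $z=0$. Otherwise the divisor bound leaves $O(H^\varepsilon)$ choices for the ideal $(z)$. All archimedean absolute values of $z$ are $O(H)$ and their product is at least one, so their logarithms are $O(1+R)$. By Dirichlet's unit theorem, each ideal has $\ll(1+R)^{O(1)}$ such generators. The total count is $O(H^{2+2\varepsilon}N^{-3})$. ∎

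**Lemma 5.** Let $u,v,R\geq0$.

(a) An element $\delta\in\Gamma$ has $O(e^{(u+v-|\delta|)/2})$ factorizations $\delta=ab$ with $a\in B(u)$ and $b\in B(v)$.

(b) A nontrivial conjugacy class of $\Gamma$ with translation length $\ell$ has $O\big((1+\ell)e^{(R-\ell)/2}\big)$ elements in $B(R)$.

*Proof.* (a) We may assume $|\delta|\le u+v$. The point $z=ao$ satisfies $d(z,o)\le u$ and $d(z,\delta o)\le v$. It suffices to place all such points in one ball of radius $(u+v-|\delta|)/2+2$.

If $|u-v|\ge|\delta|$, the smaller of the two given balls suffices. Otherwise let $w\in[o,\delta o]$ be at distance $(|\delta|+u-v)/2$ from $o$. Since triangles in $\mathbb H$ are $1$-thin, $w$ is within $1$ of $[o,z]$ or of $[\delta o,z]$. In the first case $d(z,w)\le u-d(o,w)+2$, and in the second $d(z,w)\le v-d(\delta o,w)+2$. Both bounds equal the required radius.

(b) We may assume $R\ge\ell$. Let $\gamma_0$ be a representative with axis $A$. For $\gamma=g^{-1}\gamma_0g$ we have
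$$\sinh(|\gamma|/2)=\cosh\big(d(go,A)\big)\sinh(\ell/2).$$
Since $\ell\ge\operatorname{sys}S$, the inequality $|\gamma|\le R$ forces $d(go,A)\le(R-\ell)/2+O(1)$. Multiplying $g$ on the left by a power of $\gamma_0$, we may assume that $go$ projects into a fixed segment of $A$ of length $\ell$. Such points lie in $O(1+\ell)$ balls of radius $(R-\ell)/2+O(1)$. ∎

**Lemma 6.** Let $\Delta$ be a block of level $N$, and let $\varepsilon>0$ and $u,v\geq0$.

(a) The number of $(a,b)\in B(u)\times B(v)$ with $ab\in\Delta\setminus\{1\}$ is $O(e^{(1+\varepsilon)(u+v)}N^{-3})$.

(b) The number of $(a,b)\in B(u)^2$ with $ab\in\Delta$ is $\gg e^{2u}N^{-3}$.

(c) If $R\ge6\log N$, every coset of $\Delta$ has $O(e^{(1+\varepsilon)R}N^{-3})$ elements in $B(R)$.

*Proof.* For (a), group the products $\delta=ab$ according to $j=\lceil|\delta|\rceil$. Lemmas 4 and 5(a) bound the count by a constant times
$$\sum_{j\le u+v+1}e^{(u+v-j)/2}\,e^{(1+\varepsilon)j}N^{-3}\ll e^{(1+\varepsilon)(u+v)}N^{-3}.$$

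For $h\in\Gamma/\Delta$, let $\nu(h)$ be the number of elements of $B(u)$ in the coset $h$. Since $\nu(h)=\nu(h^{-1})$, the count in (b) is $\sum_h\nu(h)^2$. By Cauchy–Schwarz this is at least $(\#B(u))^2/N^3$.

For (c), take $u=R/2+D$. Every $g\in B(R)$ is a product of two elements of $B(u)$: use an orbit point within $D$ of the midpoint of $[o,go]$. So the number of elements of $B(R)$ in a coset $h_0$ is at most
$$\sum_h\nu(h)\nu(h^{-1}h_0)\le\sum_h\nu(h)^2\ll e^{R/2}+e^{(1+\varepsilon)R}N^{-3}.$$
The two terms count the pairs with $ab=1$ and, by (a), those with $ab\in\Delta\setminus\{1\}$. The second term dominates when $R\ge6\log N$. ∎

## 3. A common geodesic with wide collars

**Proposition 7.** Fix $k\geq1$, and let $P$ be sufficiently large in terms of $k$ and $\Gamma$. Let $\Delta_i$ be at most $k$ blocks with levels in $[P,3P]$. Suppose that their intersection contains a block $\Lambda$ of level $M\in[P,(3P)^k]$. Put $r=\frac52\log P$.

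Then there is $\gamma\in\Lambda\setminus\{1\}$, with axis $A$ and with $\ell(\gamma)\le24\log M$, such that for every $i$:

1. $d(A,\delta A)\ge r$ for all $\delta\in\Delta_i\setminus\langle\gamma\rangle$;
2. $\langle\gamma\rangle\backslash A$ embeds in $\Delta_i\backslash\mathbb H$ as a nonseparating simple closed geodesic.

*Proof.* In this proof, constants may also depend on $k$. Put
$$T=24\log M,\qquad \varepsilon=\frac1{204k}.$$
For $P\ge3$ we have $T+r\le51k\log P$, so $e^{\varepsilon(T+r)}\le P^{1/4}$. Let
$$\Omega=\{(a,b)\in B(T/2)^2:ab\in\Lambda\}.$$
By Lemma 6(b),
$$\#\Omega\gg e^TM^{-3}=e^{7T/8}.\tag{2}$$

Call $\gamma\in\Lambda\setminus\{1\}$ *bad* if property 1 fails for some $i$. Since all the subgroups are normal, badness is invariant under conjugation by $\Gamma$. We show that for most pairs in $\Omega$ the product is neither trivial nor bad.

**Step 1: the weight of a conjugacy class.** Consider a nontrivial $\Gamma$-conjugacy class of translation length $\ell\le T$. By the two parts of Lemma 5, the number of pairs in $\Omega$ with product in this class is
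$$\ll\sum_{m\le T+1}e^{(T-m)/2}\cdot Te^{(m-\ell)/2}\ll T^2e^{(T-\ell)/2},\tag{3}$$
where $m$ runs over positive integers.

**Step 2: short products.** There are $O(e^{T/2})$ pairs with trivial product. A class with $\lceil\ell\rceil=j$ has a representative in $B(j+2D)$, so there are $O(e^j)$ such classes. By (3), the number of pairs whose product has translation length at most $T/2$ is
$$\ll e^{T/2}+\sum_{j\le T/2+1}T^2e^{(T+j)/2}\ll T^2e^{3T/4}.\tag{4}$$

**Step 3: long bad products.** Let $\gamma$ be bad, with $T/2<\ell=\ell(\gamma)\le T$, and put $j=\lceil\ell\rceil$. There are an index $i$, an element $\delta\in\Delta_i\setminus\langle\gamma\rangle$ and points $x,y\in A$ with $d(y,\delta x)<r$.

We normalize these data in three steps.

- Replacing $(x,\delta)$ by $(\gamma^nx,\delta\gamma^{-n})$, we arrange that $d(x,y)\le\ell/2$.
- Replacing $(x,y,\delta)$ by $(y,x,\delta^{-1})$ if necessary, we arrange that $y\in[x,\gamma x]$.
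- Conjugating by an element of $\Gamma$, we arrange that $d(o,x)\le D$.

Throughout, $\delta\notin\langle\gamma\rangle$, so $\delta\ne1$.

Put $t=\lfloor d(x,y)\rfloor\le j/2$, and choose $w\in\Gamma$ with $d(wo,y)\le D$. Then
$$|w|\le t+1+2D,\qquad |w^{-1}\delta|\le r+2D,\qquad |w^{-1}\gamma|\le j-t+2D.$$

Fix $i$, $j$ and $t$. Since $w\cdot(w^{-1}\delta)\in\Delta_i\setminus\{1\}$, Lemma 6(a) leaves
$$O\big(e^{(1+\varepsilon)(t+r)}P^{-3}\big)$$
choices for $w$. Given $w$, the element $w^{-1}\gamma$ lies in the coset $w^{-1}\Lambda$. Also $j-t\ge j/2>T/4=6\log M$. So Lemma 6(c) leaves
$$O\big(e^{(1+\varepsilon)(j-t)}M^{-3}\big)$$
choices for $\gamma$.

Summing over $i$ and $t$, the number of these bad classes with $\lceil\ell\rceil=j$ is
$$\ll Te^{(1+\varepsilon)(j+r)}P^{-3}M^{-3}.$$
Multiply by the weight (3) and sum over $j\le T+1$. The number of pairs in $\Omega$ with a long bad product is
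$$\ll T^3e^{\varepsilon(T+r)}\,\frac{e^r}{P^3}\,\frac{e^T}{M^3}\le T^3P^{-1/4}\,\frac{e^T}{M^3}.\tag{5}$$

Since $T\asymp\log P$, both (4) and (5) are negligible compared with (2). Hence some product $\gamma=ab$ is nontrivial and satisfies property 1. It has $\ell(\gamma)\le|\gamma|\le T$.

**Step 4: the geodesic does not separate.** Fix $i$, and write $X=\Delta_i\backslash\mathbb H$, $G=\Gamma/\Delta_i$ and $\ell=\ell(\gamma)$. By property 1, $A$ projects to a simple closed geodesic $c\subset X$ of length $\ell$, with an embedded open collar of width $r/2$ on each side. We use the standard averaging proof of the isoperimetric inequality for Cayley graphs (see [BaS]).

By Lemma 4, balls in $X$ of some radius $\rho=2\log P-O(1)$ are embedded, so each has area $\gg P^2$. The area of $X$ is $O(P^3)$. Packing such balls along a minimizing geodesic gives $\operatorname{diam}X\ll P\log P$.

Every element of $G$ has a representative $g$ with $|g|\le\operatorname{diam}X$. Subdivide $[o,go]$ into segments of length at most one and choose nearby orbit points. This writes every element of $G$ as a product of $O(P\log P)$ images of elements of $\Sigma=B(2D+1)$.

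Suppose that $c$ separates $X$. The group $G$ acts on $X$ by isometries. Let $x_0$ be the image of $o$, and let $U$ be the set of $g\in G$ for which $gx_0$ lies in a chosen component of $X\setminus c$.

On each side of $c$, the points of the collar at distance more than $D$ from $c$ have area
$$\ell\big(\sinh(r/2)-\sinh D\big)\gg\ell P^{5/4}.$$
Each of them is within $D$ of a point of $Gx_0$, which must lie on the same side. Therefore
$$\min\big(\#U,\#(G\setminus U)\big)\gg\ell P^{5/4}.$$

If $s\in\Sigma$ and $g\in U\triangle Us$, then $gx_0$ is within $2D+1$ of $c$. There are $O(\ell)$ such $g$. The triangle inequality for symmetric differences now gives $\#(U\triangle Uh)\ll\ell P\log P$ for all $h\in G$. On the other hand,
$$\frac1{\#G}\sum_{h\in G}\#(U\triangle Uh)=\frac{2\,\#U\,\#(G\setminus U)}{\#G}\gg\ell P^{5/4}.$$
This is a contradiction for large $P$. ∎

## 4. Gluing without loss

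**Proposition 8.** Assume the hypotheses of Proposition 7, with $P$ sufficiently large in terms of $k$ and $\Gamma$. Let $X_1,\dots,X_m$ be any list of $m\ge2$ surfaces chosen from the $\Delta_i\backslash\mathbb H$. Repetitions are allowed, and $m$ need not be bounded. Put $L=\min_j\operatorname{sys}X_j$.

Then there is a connected cover $Z\to S$ of degree $\sum_j\deg(X_j\to S)$ with
$$\operatorname{sys}Z\ge\min(L,\,5\log P).$$
If $L<5\log P$, then $\operatorname{sys}Z=L$ and
$$\operatorname{Kiss}Z\ge\frac12\sum_{j:\ \operatorname{sys}X_j=L}\operatorname{Kiss}X_j.$$

*Proof.* **Construction.** Take $\gamma$ and $A$ from Proposition 7, and let $c_j\subset X_j$ be the image of $A$. Cutting $X_j$ along $c_j$ gives a connected surface $Y_j$. Its two boundary circles $c_j^+$ and $c_j^-$ correspond to the two sides of $A$, and each is canonically identified with $\langle\gamma\rangle\backslash A$. Using these identifications, glue $c_j^+$ to $c_{j+1}^-$, with indices taken modulo $m$. The result is a closed connected hyperbolic surface $Z$. Call the glued circles *seams*.

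The maps $Y_j\to X_j\to S$ agree on the seams. A neighbourhood of each seam is identified with a neighbourhood of the core of $\langle\gamma\rangle\backslash\mathbb H$, and there the resulting map $Z\to S$ is the natural projection. Thus $Z\to S$ is a local isometry, and hence a cover. Its degree is computed by comparing areas.

**No new short geodesics.** Let $\sigma$ be a closed geodesic of $Z$. If it crosses no seam transversally, it gives a closed geodesic of the same length in some $X_j$. Its length is then at least $L$.

Otherwise the seams cut $\sigma$ into arcs. There are at least two arcs, because the two sides of each seam belong to different pieces. An arc in a piece cut from $\Delta_i\backslash\mathbb H$ lifts to a geodesic segment that leaves $A$ transversally and ends on $\delta A$, for some $\delta\in\Delta_i$. Such a segment cannot return to $A$, so $\delta\notin\langle\gamma\rangle$ and the arc has length at least $r$. Hence $\sigma$ has length at least $2r=5\log P$.

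**Most old systoles survive.** Suppose that $\operatorname{sys}X_j=L<5\log P$. Let $\sigma$ be a systole of $X_j$, and let $G$ be the deck group of $X_j\to S$. Lift $\sigma$ and $c_j$ to segments $\tilde\sigma,\tilde c\subset\mathbb H$, each of length $O_k(\log P)$.

If $g\in G$ and $g\sigma$ meets $c_j$, then $g$ has a representative in $\Gamma$ that carries a point of $\tilde\sigma$ into $\tilde c$. Cutting both segments into pieces of length at most one shows that there are $O_k(\log^2P)$ such elements. On the other hand $\#G\gg P^2$, since $X_j$ contains an embedded ball of area $\gg P^2$.

For large $P$, at least half of each $G$-orbit of systoles is therefore disjoint from $c_j$. These systoles give distinct closed geodesics of length $L$ in the interior of $Y_j\subset Z$. ∎

## 5. Adding degrees, and the proof of Theorem 3

We use two classical results.

**Hua's theorem** [H, Chapter VII, Theorem 11]. For $m\geq2$, the number of solutions in primes of
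$$\sum_{i=1}^9(p_i^3-p_i)=m$$
is $O\big(m^2/(\log m)^9\big)$.

This is the upper bound contained in Hua's asymptotic formula for the Waring–Goldbach problem for an integer-valued polynomial, applied to $(x^3-x)/6$ with $2^3+1$ variables. The singular series in that formula is bounded. We do not need its positivity.

**The Erdős–Graham theorem** [EG, Theorem 1]. Let $\mathcal B$ be a finite set of at least two positive integers with greatest common divisor $1$. Then every integer greater than $2(\max\mathcal B)^2/\#\mathcal B$ is a sum of elements of $\mathcal B$, with repetitions allowed.

**Lemma 9.** For each $\eta>0$ there is an integer $K$ such that the following holds for all large integers $P$. Let $\mathcal E\subset[P^3,27P^3]$ be a set of integers that contains $p^3-p$ for at least $\eta P/\log P$ primes $p\in(P,2P]$. Then $\gcd\mathcal E\le K$, and every multiple $n\ge KP^3$ of $\gcd\mathcal E$ is a sum of at most $n/P^3$ elements of $\mathcal E$.

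*Proof.* Let $\mathcal A\subset[P^3,72P^3]$ be the set of sums of nine of the given numbers $p^3-p$. There are $\gg_\eta P^9/(\log P)^9$ nine-tuples. By Hua's theorem, each sum arises $O(P^6/(\log P)^9)$ times. Thus $\#\mathcal A\ge\kappa P^3$ for some $\kappa=\kappa(\eta)>0$.

Put $\mathcal B=\mathcal A\cup\mathcal E$ and $w=\gcd\mathcal B=\gcd\mathcal E$. Then $\kappa P^3\le\#\mathcal B\le72P^3/w$, so $w\le72/\kappa$.

By the Erdős–Graham theorem applied to $\mathcal B/w$, every multiple of $w$ greater than $2\cdot72^2\kappa^{-1}P^3$ is a sum of elements of $\mathcal B$, hence of $\mathcal E$. Each summand is at least $P^3$. So any integer $K>2\cdot72^2/\kappa$ works. ∎

Note that $P^3\le p^3-p\le8P^3$ for every prime $p\in(P,2P]$.

**Proof of Theorem 3.** After passing to a finite cover, which changes only $m_S$ and $C_S$, we may assume that $S=\Gamma\backslash\mathbb H$ is as in Section 2.

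For each large prime $p$ that splits completely in $F$, choose a prime ideal $\mathfrak p$ of norm $p$. By strong approximation [V, Chapter 28], reduction modulo $\mathfrak p$ maps $\mathcal O^1$ onto $\mathrm{SL}_2(\mathbb F_p)$. The normal core of $\Gamma$ in $\mathcal O^1$ maps to a normal subgroup of bounded index. For large $p$ this subgroup contains all elements of order $p$, and these generate $\mathrm{SL}_2(\mathbb F_p)$. So $\Gamma[\mathfrak p]$ is a block of level $p$ and index exactly $p^3-p$.

By Chebotarev's theorem, $(P,2P]$ contains at least $\eta P/\log P$ such primes for large $P$, where $\eta=\eta(F)>0$. Let $\mathcal E$ be the set of their values $p^3-p$. Take $K\geq 9$ as in Lemma 9, and put $m_S=K!$.

Given a large multiple $n$ of $m_S$, set $P=\lfloor(n/K)^{1/3}\rfloor$, so that $KP^3\le n\le8KP^3$. Lemma 9 writes $n$ as a sum of at most $8K$ elements of $\mathcal E$. There are at least two summands, since $n>8P^3$.

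The intersection of the distinct groups $\Gamma[\mathfrak p]$ that occur is $\Gamma[\prod\mathfrak p]$, a block of level $\prod p$. Apply Proposition 8 with $k=8K$. By Lemma 4, the resulting cover of degree $n$ has systole at least
$$4\log P-O(1)=\tfrac43\log n-O(1).$$
Since $S$ has covers of every degree, the finitely many remaining $n$ are handled by enlarging $C_S$. ∎

## 6. Every genus

To remove the divisibility condition, we choose a surface of genus two that has blocks of $2$-power index and blocks of $3$-power index.

Let $Q$ be the quaternion algebra over $\mathbb Q$ of discriminant $6$, and let $\mathcal O$ be a maximal order. The set
$$\mathfrak J=\{x\in\mathcal O:6\mid\operatorname{nrd}x\}$$
is a two-sided ideal with $\mathcal O/\mathfrak J\cong\mathbb F_4\times\mathbb F_9$. Define
$$\Gamma_N=\mathcal O^1\cap(1+N\mathfrak J),\qquad X(N)=\Gamma_N\backslash\mathbb H,\qquad \Gamma=\Gamma_1,\qquad S_0=X(1).$$
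By (1), every $\gamma\in\Gamma_N\setminus\{1\}$ has $\operatorname{tr}\gamma-2\in6N^2\mathbb Z\setminus\{0\}$. Hence
$$|\operatorname{tr}\gamma|\ge6N^2-2\ge4.\tag{6}$$
In particular $\Gamma$ is torsion-free and does not contain $-1$.

**Lemma 10.** The surface $S_0$ has genus two, and $X(N)\to S_0$ has degree
$$n_N=N^3\prod_{p\mid N,\ p\ge5}(1-p^{-2}).$$
In particular $\Gamma_N$ is a block of level $N$.

*Proof.* By strong approximation, the indices can be computed locally. The group $\mathcal O^1/\Gamma$ is the product of the norm-one groups of $\mathbb F_4$ and $\mathbb F_9$, so it has order $3\cdot4=12$. The orbifold $\mathcal O^1\backslash\mathbb H$ has area $\frac\pi3(2-1)(3-1)=\frac{2\pi}3$ [V, Chapter 39]. Since $-1\notin\Gamma$, the area of $S_0$ is $6\cdot\frac{2\pi}3=4\pi$. So $S_0$ has genus two.

Let $p^a$ exactly divide $N$, with $a\ge1$. For $p\ge5$ the local index is
$$\#\mathrm{SL}_2(\mathbb Z/p^a)=p^{3a}(1-p^{-2}).$$

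For $p\in\{2,3\}$, let $\mathfrak P$ be the maximal ideal of $\mathcal O_p$. Then $[1+\mathfrak P:1+p^a\mathfrak P]=p^{4a}$. For every $b\ge0$ we have
$$\operatorname{nrd}(1+p^b\mathfrak P)=1+p^{b+1}\mathbb Z_p.$$
The inclusion $\subset$ holds because traces and norms of elements of $\mathfrak P$ lie in $p\mathbb Z_p$. For $\supset$, note that $\mathcal O_p$ contains the ring of integers $W$ of the unramified quadratic extension of $\mathbb Q_p$, and that the norm maps $1+p^{b+1}W$ onto $1+p^{b+1}\mathbb Z_p$. The index of the norm-one subgroups is therefore $p^{4a}/p^a=p^{3a}$. ∎

The next count follows Schmutz Schaller's class number method [S1].

**Lemma 11.** We have $\operatorname{sys}X(N)=L_N$ and $\operatorname{Kiss}X(N)\gg_\varepsilon n_NN^{1-\varepsilon}$.

*Proof.* Inequality (6) gives $\operatorname{sys}X(N)\ge L_N$.

Let $\theta$ be a root of $x^2+6Nx+6$, which is Eisenstein at $2$ and at $3$. Then $\mathcal R=\mathbb Z[\theta]$ is a real quadratic order of discriminant $36N^2-24$. It is maximal at $2$ and $3$, and both primes ramify in $\mathbb Q(\theta)$. Let $h$ be its class number and $u_0>1$ its fundamental unit. We use two standard results.

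- By Eichler's formula [V, Chapter 30], the optimal embeddings $\varphi:\mathcal R\to\mathcal O$ form exactly $h$ classes under conjugation by $\mathcal O^\times$. Indeed, $\mathcal O$ has class number one, and here all local embedding numbers equal one. Optimal means that $\varphi(\mathbb Q(\theta))\cap\mathcal O=\varphi(\mathcal R)$.
- By Siegel's theorem [Si] and the class number formula for orders, $h\log u_0\gg_\varepsilon N^{1-\varepsilon}$.

The element $u=1+N\theta$ has norm $1$ and trace $2-6N^2$. Since $\operatorname{nrd}\varphi(\theta)=6$, we have $\varphi(u)\in\Gamma_N$, and its translation length is $L_N$. This proves the first assertion.

The element $\varphi(u)$ determines $\varphi$, so these elements represent at least $h$ conjugacy classes of $\Gamma$. A primitive unoriented closed geodesic carries at most two classes of a given translation length. The axes therefore project to at least $h/2$ distinct primitive closed geodesics of $S_0$.

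By optimality, the centralizer of $\varphi(u)$ in $\Gamma$ lies in $\varphi(\mathcal R^\times)$. So each of these geodesics has length at least $2\log u_0$, and their full preimage in $X(N)$ has length at least $n_Nh\log u_0$.

Since $\Gamma_N$ is normal in $\Gamma$, each primitive closed geodesic in that preimage has length at most $L_N$, and so is a systole. Thus $\operatorname{Kiss}X(N)\ge n_Nh\log u_0/L_N$. The factor $L_N\ll\log(2N)$ is absorbed by adjusting $\varepsilon$. ∎

**Proof of Theorem 2.** Let $N$ be large and put $P=N$. Choose $a$ and $b$ with $N<2^a\le2N$ and $N<3^b\le3N$. Consider the set of levels
$$\mathcal N=\{2^a,3^b\}\cup\{p\text{ prime}:N<p\le2N\}.$$
By Lemma 10, the corresponding set of degrees is
$$\mathcal E=\{8^a,27^b\}\cup\{p^3-p:N<p\le2N\}\subset[N^3,27N^3].$$
Its greatest common divisor is $1$. By the prime number theorem, Lemma 9 applies with $\eta=\frac12$ and an absolute constant $K$. Put $C_0=2(K+1)$.

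Let $n\ge C_0N^3$. Since $n_N\le N^3$, we can write
$$n=q\,n_N+n',\qquad KN^3\le n'<(K+1)N^3,$$
with $q$ an integer. Then $q\,n_N\ge n/2$. By Lemma 9,
$$n'=n_{N_1}+\dots+n_{N_t},\qquad N_1,\dots,N_t\in\mathcal N,\qquad 1\le t\le K+1.$$

The blocks $\Gamma_N,\Gamma_{N_1},\dots,\Gamma_{N_t}$ have levels in $[N,3N]$. They all contain the block $\Gamma_M$, where $M=NN_1\cdots N_t$. Apply Proposition 8, with $k=K+2$, to the list consisting of $q$ copies of $X(N)$ together with $X(N_1),\dots,X(N_t)$. We obtain a connected cover $Z\to S_0$ of degree $n$.

By Lemma 11, the smallest systole in the list is $L_N$, which is less than $5\log N$ for large $N$. Hence $\operatorname{sys}Z=L_N$, and
$$\operatorname{Kiss}Z\ge\tfrac12\,q\operatorname{Kiss}X(N)\gg_\varepsilon q\,n_NN^{1-\varepsilon}\ge\tfrac12\,nN^{1-\varepsilon}.$$
Since $k$ is an absolute constant, the lower bound required on $N$ does not depend on $n$. ∎

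**Proof of Theorem 1.** For large $g$, apply Theorem 2 with $n=g-1$ and $N=\lfloor(n/C_0)^{1/3}\rfloor$. The resulting surface has genus $g$, and it is arithmetic because it covers $S_0$. Its systole is $L_N=\frac43\log g+O(1)$, and its kissing number is $\gg_\varepsilon g^{4/3-\varepsilon}$. For the finitely many remaining genera, take any cover of $S_0$ of degree $g-1$ and adjust the constants. ∎

**Proof of the Corollary.** Let $N\ge N_0$ be the largest integer with $L_N\le L$, or put $N=N_0$ if there is none. Since $L_{N+1}-L_N\ll1/N$ and $N\asymp e^{L/4}$, we have $|L_N-L|\ll e^{-L/4}$. Also
$$N^3\ll e^{3L/4}\le e^{-3C/4}g.$$
For large $C$ this gives $g-1\ge C_0N^3$, so Theorem 2 applies with $n=g-1$. ∎
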